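\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Model}{\mathrm{M}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}

\title{Stable fixed points of belief propagation and\\ optimal refutation of random regular CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To refute a random constraint satisfaction problem (CSP) is to certify an upper bound on its optimum. Known algorithms for this task are spectral or semidefinite. Known evidence of hardness includes \emph{quiet planting}: one hides a good assignment while keeping the uninformative fixed point of belief propagation stable. At constant degree, the two sides have been matched only in special cases.

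In this work, we match them for every symmetric CSP on random regular graphs and hypergraphs, at every degree that is at least the arity. We associate a computable number $v^*$ to the CSP, and for every $\eps>0$ we give:
\begin{enumerate}[label=(\roman*)]
\item a polynomial-time algorithm, captured by constant-degree Sum-of-Squares, which certifies that the optimum is at most $v^*+\eps$;
\item a planted model with a stable fixed point whose hidden assignment has value at least $v^*-\eps$.
\end{enumerate}
If stable fixed points are a barrier to detection, as is widely conjectured, then $v^*$ is the exact threshold for polynomial-time refutation and Sum-of-Squares is optimal for all these problems. This is an average-case counterpart of Raghavendra's theorem.

Unconditionally, we characterize the local limits of labeled near-Ramanujan graphs, and deduce that $v^*$ is the extremal value of the CSP on such graphs. We also exhibit a stable planting for regular NAE3SAT at degree $13$, the last degree at which spectral refutation fails.
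\end{abstract}

\section{Introduction}

In the refutation version of \textsc{Max-Cut}, the input is a random $d$-regular graph and the goal is to prove that no cut contains more than a fraction $v$ of the edges. By Friedman's theorem \cite{Fri08}, the least eigenvalue gives such a proof for $v=\frac12+\frac{\sqrt{d-1}}{d}+o(1)$. The true optimum is smaller. What is the least $v$ for which a proof can be found in polynomial time?

The question makes sense for any CSP. Consider a random instance $G$ on $n$ variables with values in $[q]$, in which each clause has $k$ variables and each variable lies in $d$ clauses. An \emph{objective} is a polynomial in the frequencies with which the multisets of $k$ labels appear on the clauses, and $\val(G)$ is its maximum over all assignments. An algorithm \emph{certifies} the bound $v$ if its output is at least $\val(G)$ on every instance, and is at most $v$ with high probability on a random one.

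\begin{example}[Cuts, colorings and independent sets]
For $k=2$ the instance is a $d$-regular graph. The fraction of bichromatic edges gives \textsc{Max-$q$-Cut}. The maximum of $(|S|-e(S))/n$ over vertex sets $S$ is the independence ratio.
\end{example}

\begin{example}[NAE3SAT]
For $k=3$ and $q=2$, the fraction of clauses whose labels are not all equal gives NAE3SAT without negations. The spectral and basic SDP threshold for regular NAE3SAT is $d=13.5$ \cite{DMOSS19}. Liu, Mohanty and Raghavendra \cite{LMR21} found that the natural planted model for NAE3SAT is detectable at a far smaller degree, and asked what a quiet planting would look like.
\end{example}

For worst-case instances the analogous question has a complete answer. Under the Unique Games Conjecture one semidefinite program is optimal for every CSP \cite{Rag08}, and its approximation ratio is computable \cite{RS09}. We prove a theorem of this kind for random regular instances, with the stability of belief propagation in the role of the Unique Games Conjecture.

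\subsection{Quiet Planting and the Stable Fixed Point Barrier}

An algorithm that certifies the bound $v$ also distinguishes random instances from instances with a planted assignment of larger value. So a planting that cannot be detected rules out refutation.

In our planted models, every incidence between a variable and a clause carries a hidden state from a finite set. The states around each variable and each clause follow prescribed distributions, and half-edges with equal states are matched at random. Only the resulting instance is revealed. Belief propagation (BP) on such a model has an uninformative fixed point, and we call the model \emph{stable} if BP contracts random perturbations of it. We call the model \emph{noisy} if a constant fraction of the states is erased before matching. The definitions are in Section~\ref{sec:prelim}.

Krzakala and Zdeborov\'a \cite{KZ09,ZK11} predicted that stability makes a planting quiet; the name below is from \cite{LMR21}. Noise is needed to exclude attacks by Gaussian elimination.

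\begin{hypothesis}[Stable fixed point barrier, regular form]\label{hyp}
No polynomial-time algorithm distinguishes a noisy stable planted model from the random instance with error probability $o(1)$.
\end{hypothesis}

\subsection{Our Results}

Call an instance \emph{$\delta$-good} if it is within $\delta$ of being Ramanujan and of being locally a tree. A \emph{process} is an invariant random labeling of the infinite tree that these instances resemble. It is \emph{Ramanujan} if all mean-zero functions of the labeling obey the spectral bound of the tree. Our main theorem is an unconditional duality between plantings and proofs.

\begin{theorem}\label{thm:main}
Let $d\ge k\ge2$ and $d\ge3$. For every $q$ and every objective, the following numbers are equal:
\begin{enumerate}[label=(\alph*)]
\item the supremum of the values of stable planted models, or equivalently of noisy stable ones;
\item the limit as $\delta\to0$ of the supremum of $\val(G)$ over $\delta$-good instances;
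\item the maximum value of a Ramanujan process;
\item the infimum of all $v$ for which there are $\delta>0$ and $D$ such that every $\delta$-good instance has a degree-$D$ Sum-of-Squares proof of $\val(G)\le v$.
\end{enumerate}
Their common value $v^*$ can be computed to any accuracy from $d$, $k$ and the objective.
\end{theorem}

\begin{theorem}[Optimal refutation]\label{thm:refute}
For every $\eps>0$, a polynomial-time algorithm certifies the bound $v^*+\eps$, and with high probability this bound has a constant-degree Sum-of-Squares proof. If Hypothesis~\ref{hyp} holds, then no polynomial-time algorithm certifies $v^*-\eps$.
\end{theorem}

The last sentence of Theorem~\ref{thm:refute} is the only conditional claim in this paper. Behind both theorems is a structural result which does not mention any objective.

\begin{theorem}\label{thm:limits}
A process is a local limit of labeled $\delta$-good instances with $\delta\to0$ if and only if it is Ramanujan.
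\end{theorem}

Finally, we apply the theory to two problems.

\begin{theorem}\label{thm:examples}
\leavevmode
\begin{enumerate}
\item For \textsc{Max-Cut}, $v^*=\frac12+\frac{\sqrt{d-1}}d$ if $d-1$ is an odd square, and $v^*$ is strictly smaller for all other $d\ge3$.
\item For NAE3SAT with $d=13$, there is a stable planted model with eight states that satisfies every clause, so $v^*=1$. For $d\ge14$ we have $v^*<1$.
\end{enumerate}
\end{theorem}

\subsection{Related Work}

\paragraph{Stability of belief propagation.}
The barrier originates in \cite{KZ09,DKMZ11}. Liu, Mohanty and Raghavendra \cite{LMR21} computed the stability condition for a general class of sparse models, and gave detection and recovery algorithms when it fails. We study the other side of their threshold, and optimize over all models in which it holds.

\paragraph{Quiet planting.}
Bandeira, Banks, Kunisky, Moore and Wein \cite{BBKMW21} used equitable block models to give evidence that spectral bounds on cuts and colorings of random regular graphs are optimal, up to integrality conditions. The attainment in Theorem~\ref{thm:examples}(1) uses their model.

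The closest work to ours is that of Kunisky and Yu \cite{KY24}. They conjectured that noisy random lifts of Ramanujan graphs are quiet, which is essentially a special case of Hypothesis~\ref{hyp}. From particular base graphs they derived lower bounds for several problems, and these are tight in some limiting regimes. Yu \cite{Yu26} studies the same detection problem for polynomial threshold functions. These works construct individual plantings. To our knowledge, it was not known that plantings and efficient certificates meet in general, or that the threshold is computable.

\paragraph{Semidefinite refutation.}
The value of the basic SDP is known for several random regular CSPs \cite{DMOSS19,MOP20}. Its optimality for random CSPs was conjectured in \cite{BKS13} in the limit of large density, and \cite{KMOW17} gives matching Sum-of-Squares lower bounds. Constraining the local statistics of an assignment is the idea of the hierarchy of \cite{BMR21}.

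\paragraph{Processes on trees.}
Ramanujan processes correspond to the Ramanujan graphings of Backhausz, Szegedy and Vir\'ag \cite{BSV15}. Approximating a process by a Markov chain on its neighborhoods is standard \cite{Bow10,BC15}, but that approximation does not control the spectrum. Our remedy adapts the quasicentral approximate units of operator algebras \cite{Arv77}.

\paragraph{Eigenvalue bounds.}
Random regular and biregular graphs are near-Ramanujan \cite{Fri08,BDH22}. We extend this to every stable planted model, using the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH24}.

\subsection{Technical Overview}

We prove (c) $\le$ (a) $\le$ (b) $\le$ (d) $\le$ (c). The inequality (b) $\le$ (a) could be obtained directly by taking noisy lifts, as in \cite{KY24}. That argument gives no way to construct good instances or to bound their value. The main step is (c) $\le$ (a), which turns an arbitrary Ramanujan process into a stable model with finitely many states.

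The first attempt is to let the state of an incidence be its labeled ball of radius $j$. The resulting model has the right value. However, its linearized BP operator is the nonbacktracking operator $B$ of the process with a projection inserted at every step, and this can increase the spectral radius. For example, on the $d$-regular tree a Ramanujan process can have correlation close to $2\sqrt{d-1}/d$ between neighbors. A two-state Markov chain with that correlation is unstable for $d\geq 3$. Increasing $j$ need not help, because the difficulty moves to the boundary of the larger ball.

Instead, each incidence chooses its radius \emph{at random} from $K$ consecutive values, and the choice is hidden. The projection is then replaced by an average $Q$ of $K$ nested projections. One step on the tree changes the radius by at most one, so $Q$ commutes with $B$ up to an error $O(1/K)$. A contraction that nearly commutes with $B$ can barely increase its spectral radius. A small amount of noise then makes the model strictly stable.

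For (a) $\le$ (b), we show that a stable planted instance is near-Ramanujan. Its expected traces are rational functions of $n$, and stability is the condition under which their first-order terms produce no outlier. For (d) $\le$ (c), compactness reduces the Ramanujan condition to finitely many quadratic inequalities, each of which has a Sum-of-Squares proof on a good instance.

\subsection{Discussion and Future Work}

\paragraph{Visible structure on the tree.}
We treat regular instances and objectives that are symmetric in the positions of a clause. We do not cover the Poisson degrees of \cite{LMR21}, or visible literals as in $k$-SAT. In those models stability involves nonbacktracking operators with arbitrary matrix weights, and our commutator estimate does not suffice.

\paragraph{Hardness in restricted models.}
Theorem~\ref{thm:main} shows that the spectral gap and local tree-likeness imply no bound below $v^*$. It would be interesting to prove that no constant level of Sum-of-Squares does better on the random instance itself.

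\paragraph{Explicit values.}
Our procedure for computing $v^*$ is not efficient. We do not know the value of $v^*$ for \textsc{Max-Cut} on cubic graphs.

\section{Preliminaries}\label{sec:prelim}

Fix $d\ge k\ge2$ with $d\ge3$, and put
\[
\rho=\sqrt{(d-1)(k-1)},\qquad y_0=\frac{\rho^2+1}{2\rho}.
\]
Note that $\rho\ge k-1$ and $y_0>1$.

\subsection{Instances and the Nonbacktracking Operator}

An \emph{instance} is a bipartite multigraph with $n$ variables of degree $d$ and $m=nd/k$ clauses of degree $k$. Its edges are called \emph{incidences}. The \emph{null model} matches the half-edges of the variables to those of the clauses uniformly at random.

For $x\in[q]^n$, let $\beta(x)$ be the distribution of the multiset of labels on a uniformly random clause. An objective is a polynomial $\Phi$ with rational coefficients, and $\val(G)=\max_x\Phi(\beta(x))$.

For a function on incidences, let $P_V$ average it over the incidences at each variable, and let $P_C$ average it over those at each clause. These are orthogonal projections. Define
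\[
R_V=dP_V-I,\qquad R_C=kP_C-I,\qquad B=R_VR_C .
\]
Thus $R_V$ and $R_C$ sum over the \emph{other} incidences at the same vertex, and $B$ is the two-step nonbacktracking operator. On the range of $P_V$, define
\[
Z=dP_VR_CP_V,\qquad Y=\frac{Z-(k-2)I}{2\rho}.
\]
The matrix $Z$ is the adjacency matrix obtained by replacing each clause with a clique. Its spectrum lies in $[-d,d(k-1)]$, so that of $Y$ lies in $[-y_0,y_0]$. Constant functions have eigenvalue $y_0$.

The \emph{ball of radius $j$} around an incidence consists of the vertices within distance $j$ of one of its endpoints.

\begin{definition}
An instance is \emph{$\delta$-good} if $\|Y\|\le1+\delta$ on mean-zero functions, and the ball of radius $\lceil1/\delta\rceil$ is a tree for all but a $\delta$ fraction of the incidences.
\end{definition}

We use the following form of the Ihara--Bass formula. Let $T_\ell$ be the Chebyshev polynomial of the first kind.

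\begin{lemma}\label{lem:ihara}
Let $P_V,P_C$ be any two orthogonal projections on a Hilbert space, and define $B,Y$ as above. If $\|Y\|\le1$, then $B$ has spectral radius at most $\rho$. For an instance and $\ell\ge1$,
\begin{equation}\label{eq:trace}
\Tr B^\ell=2\rho^\ell\,\Tr\, T_\ell(Y)+(m-n)(1-k)^\ell+(nd-m-n).
\end{equation}
\end{lemma}

\begin{proof}
The spectrum of $R_C$ is contained in $\{k-1,-1\}$. So for $z\notin\{1,1-k\}$,
\[
z-B=(I-dP_VF)(z+R_C),\qquad F=R_C(z+R_C)^{-1}=\frac{zR_C-(k-1)}{(z+k-1)(z-1)} .
\]
The operator $I-dP_VF$ is block triangular with respect to the range and the kernel of $P_V$. Its diagonal blocks are
\[
\frac{z^2-2\rho Yz+\rho^2}{(z+k-1)(z-1)}\qquad\text{and}\qquad I.
\]
For $y\in[-1,1]$, both roots of $z^2-2\rho yz+\rho^2$ have modulus $\rho$. Hence $z-B$ is invertible whenever $\|Y\|\le1$ and $|z|>\rho$.

For an instance, taking determinants gives
\[
\det(z-B)=(z+k-1)^{m-n}(z-1)^{nd-m-n}\det(z^2-2\rho Yz+\rho^2).
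\]
The $\ell$-th powers of the two roots of $z^2-2\rho yz+\rho^2$ sum to $2\rho^\ell T_\ell(y)$, which proves \eqref{eq:trace}.
\end{proof}

\subsection{Processes on the Tree}

Consider the infinite tree in which variables have degree $d$ and clauses have degree $k$. Let $\Omega$ be the compact space of labelings of its variables by $[q]$, rooted at an incidence and taken up to isomorphism. Let $W_j$ denote the isomorphism class of the labeled ball of radius $j$ around the root. A function on $\Omega$ is \emph{local} if it depends only on some $W_j$. The operators $P_V$ and $P_C$ act on local functions by averaging over the possible new roots at the same variable or clause.

\begin{definition}
A \emph{process} is a probability measure $X$ on $\Omega$ such that every local $f$ satisfies
\begin{equation}\label{eq:inv}
\E[P_Vf]=\E[P_Cf]=\E f .
\end{equation}
It is \emph{Ramanujan} if, in addition, every local $f$ with $P_Vf=f$ satisfies
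\begin{equation}\label{eq:ram}
\big|\E[f\cdot Yf]-y_0(\E f)^2\big|\le\E f^2-(\E f)^2 .
\end{equation}
Its \emph{value} is $\Phi(\beta)$, where $\beta$ is the law of the multiset of labels on the root clause.
\end{definition}

We have $P_V(f\cdot P_Vg)=P_Vf\cdot P_Vg$, and likewise for $P_C$. By \eqref{eq:inv}, both operators therefore extend to orthogonal projections on $L^2(X)$. Local functions are dense, so \eqref{eq:ram} says that $\|Y\|\le1$ on mean-zero functions.

Ramanujan processes form a compact set, which contains the constant labelings. We define $v^*$ to be their maximum value.

For an instance $G$ and an assignment $x$, let $p_R(G,x)$ be the law of $W_R$ at a uniformly random incidence. Here a ball that is not a tree is recorded as the tree ball with all labels equal to $1$. A sequence of labeled instances has \emph{local limit} $X$ if $p_R$ converges to the law of $W_R$ under $X$ for every $R$.

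\subsection{Planted Models}

\begin{definition}
A \emph{planted model} $\Model$ is specified by:
\begin{itemize}
\item {\bf (States).} A finite set $A$, with a distribution $\pi$ of full support.
\item {\bf (Variable types).} A distribution $\nu_V$ on tuples $(c;a_1,\dots,a_d)\in[q]\times A^d$.
\item {\bf (Clause types).} A distribution $\nu_C$ on tuples $(a_1,\dots,a_k)\in A^k$.
\end{itemize}
Both $\nu_V$ and $\nu_C$ are invariant under permuting the $a_i$, and under both of them each $a_i$ has law $\pi$.
\end{definition}

Unless stated otherwise the probabilities are rational, and $n$ ranges over the multiples of an integer $n_0$ that clears all denominators. To sample an instance, give each type $\tau$ to exactly $n\nu_V(\tau)$ variables or $m\nu_C(\tau)$ clauses, chosen at random. For each state $a$, match the $nd\pi(a)$ variable half-edges of state $a$ uniformly to the clause half-edges of state $a$. The labels $c$ form the planted assignment. When $|A|=1$ this is the null model.

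The \emph{broadcast process} $X_\Model$ draws the state of the root incidence from $\pi$. Moving outward, it draws the type of each vertex conditionally on the state of the incidence through which the vertex was reached. The \emph{value} of $\Model$ is that of $X_\Model$.

Exploring the balls around two random incidences samples boundedly many half-edges, without replacement, from pools of size $\Theta(n)$. By Chebyshev's inequality, the planted instance with its planted assignment therefore has local limit $X_\Model$ in probability. In particular, the value of the planted assignment converges in probability to the value of $\Model$.

\subsection{The Stability Condition}

For $g\in L^2(A,\pi)$, let $M_Vg(a)=\E_{\nu_V}[g(a_2)\mid a_1=a]$, and define $M_C$ from $\nu_C$ in the same way. Put
\[
B_\Model=(d-1)M_V\cdot(k-1)M_C,
\]
and let $\sr(\Model)$ be the spectral radius of $B_\Model$ on mean-zero functions.

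BP passes distributions on $A$ along the incidences, and $\pi$ is a fixed point. Written in terms of densities with respect to $\pi$, the derivative of an update is $M_V$ at a variable and $M_C$ at a clause. Independent perturbations at the $\rho^{2\ell}$ incidences $2\ell$ steps away thus have total variance of order $\rho^{2\ell}\|(M_VM_C)^\ell\|^2$, with the norm taken on mean-zero functions. The growth rate of this quantity is $\sr(\Model)^2/\rho^2$, the counterpart of the parameter $\lambda_L$ of \cite{LMR21}.

\begin{definition}
The model $\Model$ is \emph{stable} if $\sr(\Model)<\rho$. For $\eta\in(0,1)$, the model $\Model^\eta$ is obtained by replacing each $a_i$, in both $\nu_V$ and $\nu_C$, with a new state $*$ independently with probability $\eta$. Models of this form are \emph{noisy}.
\end{definition}

\begin{lemma}\label{lem:noise}
We have $\sr(\Model^\eta)=(1-\eta)^2\sr(\Model)$. The laws of $W_r$ under $X_\Model$ and $X_{\Model^\eta}$ differ by at most $C_r\eta$ in total variation, where $C_r$ depends only on $r,d,k$.
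\end{lemma}

\begin{proof}
Define $J:L^2(A\cup\{*\})\to L^2(A)$ by $Jg=(1-\eta)g|_A+\eta g(*)$. The matrices of $\Model^\eta$ are $J^*M_VJ$ and $J^*M_CJ$. On mean-zero functions, $JJ^*=(1-\eta)I$. Cyclically permuting a product preserves its nonzero eigenvalues, which gives the first claim.

For the second, generate both processes outward from the root. They can be coupled to agree unless some incidence in the ball is erased.
\end{proof}

\section{A stable planted model for every Ramanujan process}

\begin{theorem}\label{thm:plant}
Let $X$ be a Ramanujan process, $r\ge1$ and $\eps>0$. There is a noisy stable planted model under whose broadcast process the law of $W_r$ is within $\eps$ of its law under $X$.
\end{theorem}

\subsection{The model}

Fix a large integer $K$. The states are the pairs $(j,w)$ with $r<j\le r+K$ and $\Pr_X[W_j=w]>0$.

To sample from $\nu_V$, draw a labeled tree from $X$ and list the incidences $e_1,\dots,e_d$ at the root variable in uniformly random order. Draw $j_1,\dots,j_d$ independently and uniformly from $\{r+1,\dots,r+K\}$. Output the label of the variable together with the states
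\[
a_i=\big(j_i,\,W_{j_i}(e_i)\big).
\]
Define $\nu_C$ in the same way from the root clause. By \eqref{eq:inv}, each $a_i$ has the law $\pi$ of $(j,W_j)$ for a uniformly random $j$. So this is a planted model $\Model$, possibly with irrational probabilities.

\begin{lemma}\label{lem:stats}
The ball $W_r$ has the same law under $X_\Model$ as under $X$.
\end{lemma}

\begin{proof}
Deleting an incidence $e$ leaves two half-trees. Let $V_s(e)$ and $C_s(e)$ be the isomorphism classes of the labeled half-trees on the variable side and the clause side, truncated at depth $s$. Then $W_s(e)$ is the pair $(V_s(e),C_s(e))$. Each state records candidate values of $V_s$ and $C_s$ for all $s\le r$. We claim that under $X_\Model$ the recorded values are the actual ones.

This is clear for $s=0$. The class $V_{s+1}(e)$ consists of the label of the variable and the multiset of the $C_s(e')$ over the other incidences $e'$ at that variable. Every type in the support of $\nu_V$ comes from a labeled tree, so its recorded values satisfy the same relation. The same holds at clauses, and the claim follows by induction. The recorded value of $W_r$ has the required law by the definition of $\pi$.
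\end{proof}

\subsection{The linearized operator}

On $L^2(X)$, let $F_i$ be the conditional expectation given $W_{r+i}$, and put
\[
Q=\frac1K\sum_{i=1}^KF_i .
\]
The operators $Q$, $R_V$ and $R_C$ all preserve the mean-zero subspace.

\begin{lemma}\label{lem:compress}
$\sr(\Model)$ is at most the spectral radius of $R_VQR_CQ$ on mean-zero functions.
\end{lemma}

\begin{proof}
Define $J:L^2(A,\pi)\to L^2(X)$ by $Jg=\frac1K\sum_jg(j,W_j)$. Then $(J^*f)(j,w)=\E[f\mid W_j=w]$, so $JJ^*=Q$. Both $J$ and $J^*$ preserve means. The radii at distinct incidences are independent, so
\[
\E_{\nu_V}[g(a_1)g'(a_2)]=\frac{\E\big[P_V(Jg\cdot R_VJg')\big]}{d-1}=\frac{\langle Jg,R_VJg'\rangle}{d-1}.
\]
Thus $(d-1)M_V=J^*R_VJ$, and similarly $(k-1)M_C=J^*R_CJ$. It follows that $B_\Model=J^*R_VQR_CJ$. Every nonzero eigenvalue of this operator is an eigenvalue of $R_VQR_CJJ^*=R_VQR_CQ$.
\end{proof}

\begin{lemma}\label{lem:commute}
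For $R\in\{R_V,R_C\}$ we have $\|QR-RQ\|\le2\|R\|/K$.
\end{lemma}

\begin{proof}
Let $D_1=F_1$, let $D_i=F_i-F_{i-1}$ for $2\le i\le K$, and let $D_{K+1}=I-F_K$. These are mutually orthogonal projections that sum to $I$, and
\[
Q=\sum_{i=1}^{K+1}\frac{K+1-i}K\,D_i .
\]
If two incidences share an endpoint, the ball of radius $j$ around one lies in the ball of radius $j+1$ around the other. Hence $R$ maps the range of $F_i$ into the range of $F_{i+1}$ for $i<K$. This gives $D_{i'}RD_i=0$ for $i'\ge i+2$. Since $R$ is self-adjoint, the same holds for $i'\le i-2$. Therefore
\[
QR-RQ=\frac1K\sum_{i=1}^KD_iRD_{i+1}-\frac1K\sum_{i=1}^KD_{i+1}RD_i .
\]
Within each sum, the terms act on orthogonal subspaces and have orthogonal ranges. So each sum has norm at most $\|R\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plant}]
Choose a rational $\eta>0$ with $C_r\eta<\eps/2$, and then $\gamma>0$ with $(1-\eta)^2(1+2\gamma)<1$. All norms below are taken on the mean-zero subspace of $L^2(X)$.

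By Lemma~\ref{lem:ihara}, the spectral radius of $B$ on this subspace is at most $\rho$. So there is an $\ell$, independent of $K$, with $\|B^\ell\|\le((1+\gamma)\rho)^\ell$.

In the product $(R_VQR_CQ)^\ell$, move every $Q$ to the right end. This takes at most $2\ell^2$ exchanges. We have $\|Q\|\le1$, $\|R_V\|\le d-1$ and $\|R_C\|\le k-1$, so by Lemma~\ref{lem:commute} each exchange costs at most $2\rho^{2\ell}/K$. Hence
\[
\|(R_VQR_CQ)^\ell\|\le\|B^\ell Q^{2\ell}\|+\frac{4\ell^2\rho^{2\ell}}K\le((1+2\gamma)\rho)^\ell
\]
for $K$ large. By Lemmas~\ref{lem:compress} and~\ref{lem:noise}, $\sr(\Model^\eta)<\rho$. By Lemmas~\ref{lem:stats} and~\ref{lem:noise}, the law of $W_r$ under $X_{\Model^\eta}$ is within $\eps/2$ of its law under $X$.

It remains to make the probabilities rational. The pairs $(\nu_V,\nu_C)$ with a given state set, the required symmetry and equal marginals form a rational polytope. Near a point with $\pi>0$, both $\sr$ and the law of $W_r$ are continuous. So we may replace $\Model$ by a nearby rational point.
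\end{proof}

\section{Eigenvalue bounds}

\begin{theorem}\label{thm:eig}
Let $\Model$ be a planted model with $\sr(\Model)\le\rho$, and let $\delta>0$. An instance sampled from $\Model$ is $\delta$-good with probability $1-o(1)$. In particular, this holds for the null model.
\end{theorem}

In this section, the constants $C,c>0$ depend only on $\Model$ and $\delta$. The condition on balls follows from local convergence, so we only need to bound the spectrum.

Let $y_1,\dots,y_{n-1}\in[-y_0,y_0]$ be the eigenvalues of $Y$ on mean-zero functions. For a polynomial $h$, write
\[
\Psi_h(1/n)=\frac1n\,\E\sum_{i=1}^{n-1}h(y_i).
\]
For $D\ge1$, put
\[
g_D(t)=\prod_{a\in A}\prod_{i=0}^{2D-1}\Big(1-\frac{it}{d\pi(a)}\Big).
\]

\begin{lemma}\label{lem:rational}
If $\deg h\le D$, there is a polynomial $f_h$ of degree at most $CD$ such that $\Psi_h(1/n)=f_h(1/n)/g_D(1/n)$ for all multiples $n\ge CD$ of $n_0$. Extend $\Psi_h$ by this formula. Then $\Psi_h(0)$ and $\Psi_h'(0)$ are linear in $h$, and
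\[
|\Psi_{T_\ell}(0)|\le C,\qquad|\Psi_{T_\ell}'(0)|\le C(\ell+1)\qquad\text{for all }\ell\ge0 .
\]
\end{lemma}

\begin{proof}
By linearity it suffices to treat $h=T_\ell$ with $\ell\le D$. For $\ell=0$ we have $\Psi_h(t)=1-t$. For $\ell\ge1$, use \eqref{eq:trace} and $2\rho^\ell T_\ell(y_0)=\rho^{2\ell}+1$ to get
\begin{equation}\label{eq:psi}
2\rho^\ell\,\Psi_{T_\ell}(1/n)=-\Big(\frac dk-1\Big)(1-k)^\ell-\Big(d-\frac dk-1\Big)+\frac{\E\Tr B^\ell-\rho^{2\ell}-1}n .
\end{equation}

The trace of $B^\ell$ counts closed, cyclically nonbacktracking walks with $2\ell$ steps. Group them by \emph{pattern}. A pattern records which steps visit the same vertex, the type of each visited vertex, and which of its half-edges are used. Suppose a feasible pattern visits $v_\tau$ vertices of type $\tau$ and uses $e_a$ distinct incidences of state $a$. If $n_\tau$ is the total number of vertices of type $\tau$, then the expected number of walks with this pattern is
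\[
\frac{\prod_\tau(n_\tau)_{v_\tau}}{\prod_a(nd\pi(a))_{e_a}},
\]
where $(\cdot)_j$ is the falling factorial.

Let $v=\sum_\tau v_\tau$ and $e=\sum_ae_a\le2D$. Every visited vertex meets two distinct incidences of the walk. So $e\ge v$, with equality only if the walk goes around a single cycle. With $t=1/n$, the expression above equals $t^{e-v}$ times a polynomial of degree at most $v$, divided by a factor of $g_D(t)$. This proves the first claim. It also shows that only cycles contribute to $\lim_n\E\Tr B^\ell$.

Such a cycle has length $2j$ for some $j$ dividing $\ell$. The number of ordered pairs of distinct half-edges at a common variable with states $(a,a')$ is $nd\pi(a)\cdot(d-1)M_V(a,a')$. At clauses it is $nd\pi(a)\cdot(k-1)M_C(a,a')$. Each of the $2j$ incidences of the cycle, if it has state $a$, is present with probability $(1+o(1))/(nd\pi(a))$. Summing over the states gives
\[
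\lim_{n\to\infty}\E\Tr B^\ell=\sum_{j\mid\ell}\Tr B_\Model^{\,j}.
\]
The matrix $B_\Model$ has eigenvalue $\rho^2$ on constants, and its other eigenvalues have modulus at most $\rho$. Hence the term $j=\ell$ is within $|A|\rho^\ell$ of $\rho^{2\ell}$. Every other term has $j\le\ell/2$, so it has absolute value at most $|A|\rho^\ell$. Substituting into \eqref{eq:psi} and using $k-1\le\rho$ gives both bounds.
\end{proof}

The next lemma is the interpolation step of \cite{CGTvH24}. It uses Markov's inequality: a real polynomial $f$ of degree $s$ satisfies $\|f'\|_\infty\le2s^2\|f\|_\infty/b$ on an interval of length $b$.

\begin{lemma}\label{lem:taylor}
If $\deg h\le D$ and $|h|\le1$ on $[-y_0,y_0]$, then for all multiples $n\ge CD^2$ of $n_0$,
\[
\Big|\Psi_h(1/n)-\Psi_h(0)-\frac{\Psi_h'(0)}n\Big|\le\frac{CD^8}{n^2}.
\]
\end{lemma}

\begin{proof}
Let $s=O(D)$ bound the degrees of $f_h$ and $g_D$. Put $b=1/(C_1n_0D^2)$ for a large integer constant $C_1$, so that $\frac12\le g_D\le1$ on $[0,b]$. All norms are taken on $[0,b]$.

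At each point $1/n\in[0,b]$ with $n_0\mid n$ we have $|\Psi_h|\le1$, and hence $|f_h|\le1$. Every point of $[0,b]$ is within $n_0b^2$ of such a point. Markov's inequality gives
\[
\|f_h\|_\infty\le1+2n_0bs^2\|f_h\|_\infty,
\]
so $\|f_h\|_\infty\le2$ when $C_1$ is large. Applying Markov's inequality again, the first derivatives of $f_h$ and $g_D$ are $O(D^4)$ and their second derivatives are $O(D^8)$. Thus $\|\Psi_h''\|_\infty\le CD^8$, and Taylor's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eig}]
We may assume $1+\delta<y_0$. Let $N=\lceil\log^2n\rceil$ and define
\[
h(y)=\Pr\Big[\mathrm{Binomial}\big(N,\,y^2/y_0^2\big)\ge N(1+\delta/2)^2/y_0^2\Big].
\]
This is a polynomial of degree at most $D=2N$, with values in $[0,1]$ on $[-y_0,y_0]$. By Hoeffding's inequality, $h\le e^{-cD}$ on $[-1,1]$, and $h(y)\ge\frac12$ when $1+\delta\le|y|\le y_0$.

The coefficients of $h$ in the basis $(T_\ell)$ are at most $2e^{-cD}$ in absolute value. So Lemma~\ref{lem:rational} gives $|\Psi_h(0)|+|\Psi_h'(0)|\le CD^2e^{-cD}$. By Lemma~\ref{lem:taylor},
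\[
\Pr\Big[\max_i|y_i|>1+\delta\Big]\le2n\Psi_h(1/n)\le CnD^2e^{-cD}+\frac{CD^8}n=o(1).\qedhere
\]
\end{proof}

\section{A refutation algorithm}

We encode an assignment by the indicators $u_{v,c}=\mathbf 1[x_v=c]$, subject to the axioms $u_{v,c}^2=u_{v,c}$, $u_{v,c}u_{v,c'}=0$ for $c\ne c'$, and $\sum_cu_{v,c}=1$. A \emph{Sum-of-Squares (SoS) proof} of $f\ge0$ writes $f$ as a sum of squares modulo these axioms. Sums and products of inequalities with constant-degree proofs again have constant-degree proofs.

A nonnegative function of boundedly many labels has a constant-degree proof, because it is a nonnegative combination of idempotent monomials. We use this as follows. Call a polynomial a \emph{$\delta$-error} if it has the form $\sum_i\alpha_i\phi_i$, where each $\phi_i$ is a function of boundedly many labels, $|\phi_i|\le1$, and $\sum_i|\alpha_i|=O(\delta)$. If $E$ is a $\delta$-error, then $O(\delta)\pm E\ge0$ has a constant-degree proof.

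\subsection{A finite relaxation}

List the constraints \eqref{eq:inv} and \eqref{eq:ram} for all rational-valued local functions, writing each as a pair of inequalities. Let $\mathcal C_i$ consist of the first $i$ constraints, each relaxed by an additive $1/i$.

For a large enough $R=R(i)$, these are polynomial inequalities in the law $p$ of $W_R$. The objective is also a polynomial in $p$, which we denote by $\Phi(p)$. Let $v_i$ be the maximum of $\Phi(p)$ over probability vectors $p$ that satisfy $\mathcal C_i$.

\begin{lemma}\label{lem:compact}
We have $v_i\ge v^*$ for all $i$, and $v_i\to v^*$.
\end{lemma}

\begin{proof}
Every Ramanujan process satisfies $\mathcal C_i$, so $v_i\ge v^*$. Extend a maximizer for each $i$ to a probability measure on $\Omega$. Any weak limit point satisfies all the listed constraints exactly. By continuity in $f$, it is a Ramanujan process. Hence $\limsup v_i\le v^*$.
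\end{proof}

\begin{lemma}\label{lem:sound}
For each $i$ there is $\delta>0$ such that, on every $\delta$-good instance $G$, the vector $p_R(G,x)$ satisfies $\mathcal C_i$ for all $x$. Moreover, each inequality has an SoS proof whose degree does not depend on $G$.
\end{lemma}

\begin{proof}
For a local $f$, define $\hat f$ on the incidences of $G$ by evaluating $f$ on the labeled ball that determines it, and setting $\hat f=0$ if that ball is not a tree. If $P_Vf=f$, we use a ball around the variable, so that $P_V\hat f=\hat f$. Take $\delta$ so small that $1/\delta$ exceeds $R$ and all these radii by at least $2$.

Consider the expectations of $f$, $P_Vf$, $P_Cf$, $f^2$ and $f\cdot Yf$ under $p_R(G,x)$. Compare them with the averages over $G$ of $\hat f$, $P_V\hat f$, $P_C\hat f$, $\hat f^2$ and $\hat f\cdot Y\hat f$. The corresponding summands agree at all but a $\delta$ fraction of the incidences, so each difference is a $\delta$-error. The same is then true of the difference between $(\E f)^2$ and the squared average of $\hat f$.

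On $G$, the identities \eqref{eq:inv} hold exactly for $\hat f$. Since $G$ is $\delta$-good, the two quadratic forms
\[
(1+\delta)\big(\E\hat f^2-(\E\hat f)^2\big)\pm\big(\E[\hat f\cdot Y\hat f]-y_0(\E\hat f)^2\big)
\]
are positive semidefinite in $\hat f$, where $\E$ now averages over $G$. They are therefore sums of squares of polynomials of bounded degree. The term $\delta(\E\hat f^2-(\E\hat f)^2)$ is itself a $\delta$-error. For small $\delta$, the slack $1/i$ absorbs all the errors.
\end{proof}

\begin{theorem}\label{thm:sos}
For every $\eps>0$ there are $\delta>0$ and $D$ such that every $\delta$-good instance has a degree-$D$ SoS proof of $\val(G)\le v^*+\eps$.
\end{theorem}

\begin{proof}
We use Schm\"udgen's theorem \cite{Sch91}: if the set $\{g_1\ge0,\dots,g_s\ge0\}$ is compact, then every polynomial that is strictly positive on it is a sum of terms $\sigma\prod_{j\in S}g_j$, with $S\subseteq[s]$ and $\sigma$ a sum of squares.

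Choose $i$ with $v_i<v^*+\eps/2$. Apply the theorem to $v^*+\eps/2-\Phi(p)$, on the set defined by $\mathcal C_i$, $p\ge0$ and $\sum_wp_w=1$. The resulting identity does not depend on $G$.

Now substitute $p=p_R(G,x)$, whose entries are polynomials of bounded degree in the $u_{v,c}$. The constraints $p\ge0$ and $\sum_wp_w=1$ have constant-degree proofs, and so do those in $\mathcal C_i$ by Lemma~\ref{lem:sound}. This proves $\Phi(p_R(G,x))\le v^*+\eps/2$. Finally, $\Phi(\beta(x))-\Phi(p_R(G,x))$ is a $\delta$-error, and we can decrease $\delta$ so that it contributes at most $\eps/2$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:plant} with $r=1$ shows that (c) is at most the supremum over noisy stable models. By Theorem~\ref{thm:eig} and local convergence, every stable model produces $\delta$-good instances whose planted assignment has nearly the value of the model. So the supremum over all stable models is at most (b). Soundness of SoS gives (b) $\le$ (d), and Theorem~\ref{thm:sos} gives (d) $\le$ (c).

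To compute $v^*$, run two searches in parallel. The first enumerates rational planted models and records the values of the stable ones. The second approximates $v_1,v_2,\dots$ from above. Both steps are effective, since the first-order theory of the reals is decidable. The lower bounds converge to $v^*$ by (a), and the upper bounds do so by Lemma~\ref{lem:compact}. Stop when they are within the desired accuracy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refute}]
Take $\delta$ from Theorem~\ref{thm:sos} for $\eps/2$, and a rational $v\in[v^*+\eps/2,\,v^*+\eps]$. By computing eigenvalues approximately and inspecting balls, one can accept all $(\delta/2)$-good instances and only $\delta$-good instances in polynomial time. Output $v$ upon acceptance, and otherwise output a trivial upper bound on $\Phi$. The output is always valid. By Theorem~\ref{thm:eig}, it equals $v$ with high probability on the null model.

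Conversely, take a noisy stable model of value greater than $v^*-\eps/2$. On its instances, any valid output exceeds $v^*-\eps$ with high probability. An algorithm that certifies $v^*-\eps$ would therefore distinguish this model from the null model with error $o(1)$, contradicting Hypothesis~\ref{hyp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
By Lemma~\ref{lem:sound}, a local limit of $\delta$-good instances with $\delta\to0$ satisfies every $\mathcal C_i$. So it is Ramanujan.

Conversely, let $X$ be Ramanujan. For each $r$, apply Theorem~\ref{thm:plant} with $\eps=1/r$. By Theorem~\ref{thm:eig} and local convergence, a large sample from the resulting model is $(1/r)$-good and has $p_r$ within $2/r$ of the law of $W_r$ under $X$. These samples have local limit $X$.
\end{proof}

\section{Two examples}

We now prove Theorem~\ref{thm:examples}. Labels are $\pm1$, and $x$ denotes the label of the root variable. In a Ramanujan process, the spectrum of $Z$ is bounded below by $k-2-2\rho$. Hence
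\begin{equation}\label{eq:hoffman}
\E[x\cdot Zx]\ge k-2-2\rho,
\end{equation}
with equality only if $Zx=(k-2-2\rho)x$ almost surely.

\subsection{Max-Cut}

Here $k=2$, and the value of a process is $\frac12-\frac1{2d}\E[x\cdot Zx]$. By \eqref{eq:hoffman}, $v^*\le\frac12+\frac\rho d$. Suppose equality holds. The maximum defining $v^*$ is attained, so in some process the labels of the $d$ neighbors of the root sum to $-2\rho x$. Thus $2\sqrt{d-1}$ is an integer with the parity of $d$. This forces $d-1$ to be an odd square.

Conversely, suppose $d-1$ is an odd square. Give each variable a uniform label and exactly $d/2+\rho$ cut edges. The state of an incidence records the label and whether the edge is cut. This model has value $\frac12+\frac\rho d$.

On $L^2(A,\pi)$ we have $(d-1)M_V=dP_V-I$, where $P_V$ is the conditional expectation given the label. Also $M_C$ is a self-adjoint involution, so $M_C=2P_C-I$ for an orthogonal projection $P_C$. The mean-zero part of the range of $P_V$ is spanned by $x$, and $Yx=-x$. Lemma~\ref{lem:ihara} gives $\sr(\Model)\le\rho$. By Lemma~\ref{lem:noise}, arbitrarily small noise makes the model stable. So $v^*=\frac12+\frac\rho d$.

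\subsection{NAE3SAT}

Here $k=3$. If every clause is satisfied, then $\E[x\cdot Zx]=-2d/3$. By \eqref{eq:hoffman}, this requires $2d/3+1\le2\sqrt{2(d-1)}$, which fails for $d>13.5$. Hence $v^*<1$ for $d\ge14$.

Now let $d=13$, so that $\rho=\sqrt{24}$. A satisfied clause has one \emph{minority} variable and two \emph{majority} variables. A state consists of a label, a role (minority or majority), and a class (\emph{light} or \emph{heavy}).

\begin{itemize}
\item {\bf (Variables).} The label is uniform. With probability $2/3$ the variable is light, and is the minority in exactly $4$ of its clauses. Otherwise it is heavy, and is the minority in exactly $5$.
\item {\bf (Clauses).} The position and the label of the minority are uniform, and the majority has the opposite label. The two majority variables are independently heavy with probability $4/13$. If $t$ of them are heavy, then the minority is heavy with probability $7/13-t/4$.
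\end{itemize}

Order the pairs of role and class as (minority, light), (minority, heavy), (majority, light), (majority, heavy). Both distributions give them probabilities $\frac1{39}(8,5,18,8)$, independently of the label. So this is a planted model, and it satisfies every clause.

Functions on the states split into those that are even ($s=1$) and odd ($s=-1$) in the label. On each part,
\[
12M_V=\begin{pmatrix}3&0&9&0\\0&4&0&8\\4&0&8&0\\0&5&0&7\end{pmatrix},\qquad
2M_C=\begin{pmatrix}
0&0&\frac{63s}{52}&\frac{41s}{52}\\[3pt]
0&0&\frac{108s}{65}&\frac{22s}{65}\\[3pt]
\frac{7s}{13}&\frac{6s}{13}&\frac9{13}&\frac4{13}\\[3pt]
\frac{41s}{52}&\frac{11s}{52}&\frac9{13}&\frac4{13}
\end{pmatrix}.
\]
After multiplication by $1040$, the characteristic polynomials of the product are
\begin{align*}
s=1:&\quad(z-24)\,(1040z^3+3360z^2-2925z-1404),\\
s=-1:&\quad\chi(z)=1040z^4+5600z^3-17325z^2-90180z+33696 .
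\end{align*}
The root $24$ belongs to the constants. The cubic has signs $-,+,-,+$ at $-4,-1,0,1$, so its roots lie in $(-4,1)$.

The quartic changes sign on $(0.35,0.36)$ and on $(3.9,4)$. Let $z_1,z_2$ be roots in these intervals, and write $\chi(z)=1040(z-z_1)(z-z_2)\,w(z)$. The monic quadratic $w$ has constant term $32.4/(z_1z_2)\in(0,24)$. Moreover,
\[
\chi(\pm\sqrt{24})=216936\pm44220\sqrt{24}>0,
\]
so $w(\pm\sqrt{24})>0$. These facts place both roots of $w$ in the open disc of radius $\sqrt{24}$. The model is therefore stable, and $v^*=1$. This completes the proof of Theorem~\ref{thm:examples}.

\begin{remark}
Numerically, $\sr(\Model)^2/\rho^2\approx0.974$. The correlation between classes is needed: if the three classes in a clause are independent, this ratio is $216/169>1$.

The model is invariant under negating all labels. So one may match half-edges by role and class alone, and reveal the relative sign of the two labels as a negation. This changes the derivatives of BP only by signs. It gives a stable planting for regular NAE3SAT with negations as well, answering the question of \cite{LMR21} in the regular setting.
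\end{remark}

\begin{thebibliography}{BBKMW21}
\small

\bibitem[Arv77]{Arv77} W.~Arveson. Notes on extensions of $C^*$-algebras. \emph{Duke Math. J.} 44, 1977.

\bibitem[BBKMW21]{BBKMW21} A.~S. Bandeira, J.~Banks, D.~Kunisky, C.~Moore, and A.~S. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. \emph{COLT}, 2021.

\bibitem[BC15]{BC15} C.~Bordenave and P.~Caputo. Large deviations of empirical neighborhood distribution in sparse random graphs. \emph{Probab. Theory Related Fields} 163, 2015.

\bibitem[BDH22]{BDH22} G.~Brito, I.~Dumitriu, and K.~D. Harris. Spectral gap in random bipartite biregular graphs and applications. \emph{Combin. Probab. Comput.} 31, 2022.

\bibitem[BKS13]{BKS13} B.~Barak, G.~Kindler, and D.~Steurer. On the optimality of semidefinite relaxations for average-case and generalized constraint satisfaction. \emph{ITCS}, 2013.

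\bibitem[BMR21]{BMR21} J.~Banks, S.~Mohanty, and P.~Raghavendra. Local statistics, semidefinite programming, and community detection. \emph{SODA}, 2021.

\bibitem[Bow10]{Bow10} L.~Bowen. Non-abelian free group actions: Markov processes, the Abramov--Rohlin formula and Yuzvinskii's formula. \emph{Ergodic Theory Dynam. Systems} 30, 2010.

\bibitem[BSV15]{BSV15} \'A.~Backhausz, B.~Szegedy, and B.~Vir\'ag. Ramanujan graphings and correlation decay in local algorithms. \emph{Random Structures Algorithms} 47, 2015.

\bibitem[CGTvH24]{CGTvH24} C.-F. Chen, J.~Garza-Vargas, J.~A. Tropp, and R.~van Handel. A new approach to strong convergence. arXiv:2405.16026.

\bibitem[DKMZ11]{DKMZ11} A.~Decelle, F.~Krzakala, C.~Moore, and L.~Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E} 84, 2011.

\bibitem[DMOSS19]{DMOSS19} Y.~Deshpande, A.~Montanari, R.~O'Donnell, T.~Schramm, and S.~Sen. The threshold for SDP-refutation of random regular NAE-3SAT. \emph{SODA}, 2019.

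\bibitem[Fri08]{Fri08} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.

\bibitem[KMOW17]{KMOW17} P.~K. Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of squares lower bounds for refuting any CSP. \emph{STOC}, 2017.

\bibitem[KY24]{KY24} D.~Kunisky and X.~Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. \emph{FOCS}, 2024.

\bibitem[KZ09]{KZ09} F.~Krzakala and L.~Zdeborov\'a. Hiding quiet solutions in random constraint satisfaction problems. \emph{Phys. Rev. Lett.} 102, 2009.

\bibitem[LMR21]{LMR21} S.~Liu, S.~Mohanty, and P.~Raghavendra. On statistical inference when fixed points of belief propagation are unstable. arXiv:2101.10882.

\bibitem[MOP20]{MOP20} S.~Mohanty, R.~O'Donnell, and P.~Paredes. The SDP value for random two-eigenvalue CSPs. \emph{STACS}, 2020.

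\bibitem[Rag08]{Rag08} P.~Raghavendra. Optimal algorithms and inapproximability results for every CSP? \emph{STOC}, 2008.

\bibitem[RS09]{RS09} P.~Raghavendra and D.~Steurer. How to round any CSP. \emph{FOCS}, 2009.

\bibitem[Sch91]{Sch91} K.~Schm\"udgen. The $K$-moment problem for compact semi-algebraic sets. \emph{Math. Ann.} 289, 1991.

\bibitem[Yu26]{Yu26} X.~Yu. Analysis of polynomial threshold functions on random regular graphs: computational complexity of detecting noisy random lifts. arXiv:2608.28539.

\bibitem[ZK11]{ZK11} L.~Zdeborov\'a and F.~Krzakala. Quiet planting in the locked constraint satisfaction problems. \emph{SIAM J. Discrete Math.} 25, 2011.

\end{thebibliography}

\end{document}
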